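\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sM}{\mathsf M}
\newcommand{\st}{\mathsf t}
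\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bK}{\mathbf K}
\newcommand{\bU}{\mathbf U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\bff}{\mathbf f}

\begin{document}

\title[Asymptotic stability beyond all orders for the $\phi^4$ kink]
{Asymptotic stability beyond all orders for the $\phi^4$ kink under general finite energy perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary small perturbations in $H^1\times L^2$ of the kink of the 1D $\phi^4$ model. No parity and no spatial decay are assumed, so the translation mode, the internal mode and the threshold resonance all take part in the dynamics. We prove that the kink acquires an asymptotic velocity, and that a perturbation of size $\delta$ relaxes as $t\to\infty$, locally in the energy space, to a remainder smaller than any power of $\delta$. The same holds for solutions that stay near the soliton of the focusing cubic Klein-Gordon equation. The mechanism is the resonant quadratic interaction that Lindblad, L\"uhrmann, Schlag and Soffer identified as the cause of a logarithmic slow-down of dispersive decay. We show that it acts as a Fermi golden rule at the threshold. Whether the remainder vanishes exactly is left open.
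\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior as $t\to\infty$ of finite energy solutions to
\begin{equation}\label{eq:main}
 \pt^2\phi-\px^2\phi+W'(\phi)=0\quad\text{on }\R^{1+1}
\end{equation}
near a static solution $K$, in the two cases
\begin{align*}
 &\text{(K)} & W(\phi)&=\tfrac12(1-\phi^2)^2, & K(x)&=\tanh x, & m&=2,\\
 &\text{(S)} & W(\phi)&=\tfrac12\phi^2-\tfrac14\phi^4, & K(x)&=\sqrt2\sech x, & m&=1.
\end{align*}
The first is the kink of the $\phi^4$ model, and the second is the soliton of the focusing cubic Klein-Gordon equation. In both cases the linearized operator is
\[
 \cL=-\px^2+W''(K)=-\px^2+m^2-6\sech^2x.
\]
Its potential is non-generic: the bounded function $\varphi=3\tanh^2x-1$ solves $\cL\varphi=m^2\varphi$. We impose no condition that would suppress this threshold resonance.

\subsection{Motivation}

The asymptotic stability of the $\phi^4$ kink under general perturbations is a central open problem for scalar field equations on the line. Besides the zero eigenvalue, the operator $\cL$ has an internal mode and a threshold resonance. It is well understood how an internal mode is damped by a nonlinear Fermi golden rule \cite{Sig,SW,KMM17}. The threshold resonance is a more serious matter. It destroys the coercivity on which virial arguments rest. For the sine-Gordon equation it gives rise to wobbling kinks, which are time-periodic solutions arbitrarily close to the kink.

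Lindblad-L\"uhrmann-Schlag-Soffer \cite{LLSS}, building on \cite{LLS}, isolated the effect of the resonance in a model with a localized quadratic nonlinearity $\alpha(x)u^2$. Threshold oscillations generate a second harmonic, which lies in the continuous spectrum. If the distorted Fourier transform of $\alpha\varphi^2$ does not vanish at the corresponding frequency, then the decay of small solutions slows down along two rays. They also showed that this coefficient vanishes for the sine-Gordon kink.

We use the same interaction as a source of stability. The second harmonic carries energy away, so a threshold oscillation cannot persist near the kink. The difficulty is to prove this for the full equation and for all times. The nonlinearity is not localized, and the far field need not disperse: it may contain any number of extremely long-lived breather-like lumps.

\subsection{Previous results}

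Orbital stability of kinks goes back to Henry-Perez-Wreszinski \cite{HPW}. Kowalczyk-Martel-Mu\~noz \cite{KMM17} proved that the $\phi^4$ kink is asymptotically stable, locally in the energy space, under \emph{odd} perturbations. Oddness removes both the translation mode and the resonance. See \cite{KM22,CM} for extensions, and Delort-Masmoudi \cite{DM} for long-time dispersive estimates in the odd class.

Without symmetry, Kowalczyk-Martel-Mu\~noz-Van Den Bosch \cite{KMMV} found a criterion for asymptotic stability that excludes internal modes. Very recently Chen-Li-Yang \cite{CLY} allowed one internal mode; they also report on independent work of Kowalczyk and Martel with several. The theorems in \cite{KMMV,CLY} do not allow a threshold resonance. Thus \cite{CLY} covers certain deformations of the $\phi^4$ potential, but not the $\phi^4$ model. For the sine-Gordon kink under general weighted perturbations see Chen-L\"uhrmann \cite{CL} and the references there.

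For the focusing Klein-Gordon equation with power $p>3$, conditional asymptotic stability of the soliton under even perturbations was proved in \cite{KMM22}. For the resonant power $p=3$, L\"uhrmann-Schlag \cite{LS} obtained decay estimates for even weighted perturbations, and Palacios-Pusateri \cite{PP} obtained time-averaged local energy bounds for even finite energy perturbations. Both results hold on exponentially long time intervals.

The work closest to our use of the resonance is that of Kowalczyk-Martel \cite{KM25}. They study small \emph{time-periodic} solutions of a Klein-Gordon model with a localized quadratic term and no linear potential. Assuming a relation between amplitude and energy, they show that such solutions are to leading order sums of sine-Gordon breathers, and that a Fermi golden rule at the threshold forces these breathers away from the origin. They record that even the existence of wobbling kinks near the $\phi^4$ kink is open.

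\subsection{Main result}

Let $\bphi=(\phi,\pt\phi)$, $\cH(J)=H^1(J)\times L^2(J)$, $\cH=\cH(\R)$ and $\cH_R=\cH((-R,R))$. For $|c|<1$ put
\[
 K_c(x)=K\bigl(x/\sqrt{1-c^2}\bigr),\qquad \bK_c=(K_c,-cK_c').
\]
Solutions are always such that $\bphi-\bK_0$ is continuous in time with values in $\cH$. We call a solution \emph{$\delta$-close} on a time interval if $\inf_y\|\bphi(t,\cdot+y)-\bK_0\|_{\cH}\le\delta$ throughout that interval.

\begin{theorem}\label{thm:main}
For every $N\ge1$ there is $\delta_N>0$ with the following property. Let $0<\delta\le\delta_N$, and let $\phi$ solve \eqref{eq:main} in one of these situations.
\begin{itemize}
 \item (Kink) The model is {\rm(K)} and $\|\bphi(0)-\bK_0\|_{\cH}\le\delta$.
 \item (Soliton) The model is {\rm(S)} and $\phi$ is $\delta$-close on $[0,\infty)$.
\end{itemize}
Then there exist $y\in C^2([0,\infty))$ and a velocity $v$, $|v|\les\delta$, such that $y(t)/t\to v$ as $t\to\infty$ and, with $R=\delta^{-1/20}$,
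\begin{equation}\label{eq:thm}
 \limsup_{t\to\infty}\Bigl(\bigl\|\bphi(t,\cdot+y(t))-\bK_v\bigr\|_{\cH_R}+|\dot y(t)-v|\Bigr)\le\delta^N.
\end{equation}
\end{theorem}

To our knowledge this is the first relaxation result as $t\to\infty$ for the $\phi^4$ kink outside the odd class. We add some comments.

\begin{itemize}
\item[(i)] We do not prove that the left-hand side of \eqref{eq:thm} is zero, so asymptotic stability in the strict sense remains open. Heuristically, an error beyond all orders is the natural limit of perturbation theory here. Both equations have small breathers to all orders in the amplitude, and their radiation is exponentially small \cite{SK,GGSZ}. To reach zero one must rule out that a configuration of such breathers stays bound to the kink at a large distance, with all radiation cancelling exactly.

\item[(ii)] The theorem is false for the sine-Gordon equation. Its wobbling kinks at distance $\delta$ from the kink oscillate with local amplitude of order $\delta^2$, see \cite{PP}. What separates (K) and (S) from sine-Gordon is Lemma~\ref{lem:fgr} below.

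\item[(iii)] If $\phi$ is periodic in time up to a translation, then so is the quantity in \eqref{eq:thm}, and the bound holds for all $t$. Hence a $\phi^4$ wobbling kink at distance $\delta$ from the kink, if there is one, agrees with a kink on $|x-y(t)|\le\delta^{-1/20}$ up to $O(\delta^N)$ for every $N$. No assumption on its period or profile is needed.

\item[(iv)] In case (S) the theorem applies in particular on the even center-stable manifold described in \cite{PP}, but evenness is not required.

\item[(v)] The exponent $1/20$ is not optimized. The proof uses compactness and gives no rate in $t$.
\end{itemize}

\subsection{Proof ideas}

We follow the compactness and rigidity scheme of Martel-Merle \cite{MM}. There are three steps.

The local conservation laws say that the energy-momentum tensor is the Hessian of a potential $\Phi(t,x)$. If the pressure were nonnegative, $\Phi$ would be convex in $t$. The pressure does become negative, but only slightly so where the energy density is low. A sup-convolution in $x$ selects such places automatically. In Section~\ref{sec:limit} we deduce that $\Phi$ is convex along timelike segments of length $T$ up to an error $O(T^{2/3})$. This yields the asymptotic velocity, in a way reminiscent of the convexity arguments of $N$-body scattering \cite{De}. It also shows that all limits of $\phi$ as $t\to\infty$ are entire solutions that neither emit nor absorb radiation.

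In Section~\ref{sec:far} we prove that, away from the kink, such a solution is concentrated at zero spatial frequency up to an error beyond all orders. Suppose that the part at frequencies above $\mu$ has energy $\eps$. After Shatah's normal form \cite{Sh}, it evolves linearly for a time slightly shorter than $\eps^{-2}$. Its interaction with the slow background is controlled by a bilinear virial identity of the kind used in \cite{PV,IT}. It therefore spends most of this time where the energy density is low, and there Section~\ref{sec:limit} shows that it is small. Its energy above a slightly higher frequency is thus at most $\delta^{1/120}\eps$, and the argument can be iterated.

In Section~\ref{sec:proof} we suppose that the local deviation from the kink exceeds $\delta^N$, normalize it, and let $\delta\to0$. The limit is a nonzero solution of the linearized equation built from eigenfunctions and threshold states. The far-field bound is strong enough to show that its square generates no second harmonic. This contradicts the Fermi golden rule. Since the limit may grow in $x$, we need the resonance condition of \cite{LLSS} for the whole two-dimensional space of threshold states.

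\subsection{Notation and conventions}

Throughout, $\delta$ is sufficiently small. We write $\Box=\pt^2-\px^2$, $D=-i\px$ and $\jap x=(1+|x|^2)^{1/2}$. A quantity is $O(\delta^\infty)$, or \emph{negligible}, if it is $O(\delta^l)$ for every $l$. We fix an even smooth cutoff $\chi_0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set $P_{\le\kappa}=\chi_0(D/\kappa)$, $P_{>\kappa}=1-P_{\le\kappa}$. Squares in $\R^{1+1}$ have sides parallel to the axes, and $2Q$ is the concentric double of $Q$.

Let $\phi_\pm=K(\pm\infty)$. For either sign, $u=\phi-\phi_\pm$ solves
\begin{equation}\label{eq:vac}
 (\Box+m^2)u=\cN(u):=\alpha u^2+\beta u^3
\end{equation}
with real constants $\alpha,\beta$. We refer to $K$ as the kink in both models.

\section{Spectral Theory and Linear Estimates}

\subsection{The Fermi golden rules}

Write $\st=\tanh x$. The P\"oschl-Teller operator $\cL$ has the eigenvalues $m^2-4$ and $m^2-1$, with eigenfunctions $\sech^2x$ and $Y=\st\sech x$. Its kernel is spanned by $K'$. The functions
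\[
 f(x,k)=e^{ikx}\bigl(3\st^2-3ik\st-1-k^2\bigr)
\]
solve $\cL f=(m^2+k^2)f$, and $f(\cdot,\pm k)$ are linearly independent for real $k\ne0$. Taking $f$ and $\partial_kf$ at $k=0$, we find all solutions of $\cL V=m^2V$:
\begin{equation}\label{eq:threshold}
 V=(a+bx)\varphi-3b\,\st,\qquad a,b\in\mathbb C.
\end{equation}
In this subsection $\int F\,dx$ means $\lim_{R\to\infty}\int\chi_0(x/R)F\,dx$.

\begin{lemma}\label{lem:fgr}
Let $\omega=m$, or let $\omega=\sqrt3$ in case {\rm(K)}. Let $V$ be a complex-valued, polynomially bounded solution of $\cL V=\omega^2V$. If
\[
 \int W'''(K)\,V^2f(x,k)\,dx=0\quad\text{for both }k=\pm\sqrt{4\omega^2-m^2},
\]
then $V=0$.
\end{lemma}

The statement for the internal mode is known, see \cite{KMM17,DM}. So is the case $b=0$ in model (S), see \cite{LS}.

\begin{proof}
The function $W'''(K)$ is a nonzero multiple of $g=\tanh x$ in case (K) and of $g=\sech x$ in case (S). For real $s\ne0$, the integral $\Gamma(s)=\int ge^{isx}dx$ equals $i\pi/\sinh(\pi s/2)$, respectively $\pi/\cosh(\pi s/2)$. Integrating $(g\st^n)'e^{isx}$ by parts gives $\int g\st^ne^{isx}dx=p_n(is)\Gamma(s)$, where the polynomials $p_n(\sigma)$ are determined by $p_{-1}=0$, $p_0=1$ and
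\[
 \text{(K)}\quad p_{n+1}=p_{n-1}+\frac{\sigma p_n}{n+1},\qquad\qquad
 \text{(S)}\quad p_{n+1}=\frac{np_{n-1}+\sigma p_n}{n+1}.
\]

If $\omega=\sqrt3$, then $V$ is a multiple of $Y$ and $k^2=8$. At $\sigma=ik$ we have $p_2=p_4=-3$, $p_3=0$, $ikp_5=\frac{24}5$ and $p_6=-\frac{11}5$. Hence
\[
 \int gY^2f\,dx=3\bigl(-p_6+4p_4-3p_2+ik(p_5-p_3)\bigr)\Gamma(k)=12\,\Gamma(k)\ne0.
\]

Now let $\omega=m$, so that $V$ is given by \eqref{eq:threshold}. For fixed $k$ define polynomials $A_0,A_1,A_2$ by
\[
 \int g\,\varphi^{2-j}(3\st)^j\bigl(3\st^2-3ik\st-1-k^2\bigr)e^{isx}dx=A_j(is)\Gamma(s).
\]
The recursions give the following values at $\sigma=ik$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cccccc}
 & k^2 & A_0 & A_0' & A_1 & A_0'' & A_1' & A_2\\ \hline
 \text{(K)} & 12 & -256 & \frac{624}5ik & \frac{624}5ik & \frac{1464}5 & \frac{1452}5 & 288\\
 \text{(S)} & 3 & -4 & \frac{84}5ik & \frac{84}5ik & \frac{204}5 & \frac{192}5 & 36
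\end{array}
\]
In both rows $A_0'=A_1$ and $A_0''-2A_1'+A_2=0$. Multiplication by $x$ corresponds to $\partial_\sigma=-i\partial_s$. Therefore
\begin{align*}
 \int gV^2f\,dx&=(a+b\partial_\sigma)^2(A_0\Gamma)-2b(a+b\partial_\sigma)(A_1\Gamma)+b^2A_2\Gamma\\
 &=A_0\bigl(a^2\Gamma(k)-2iab\,\Gamma'(k)-b^2\Gamma''(k)\bigr).
\end{align*}
The functions $\Gamma,\Gamma''$ have one parity and $\Gamma'$ has the other. So the hypothesis gives $ab\,\Gamma'(k)=0$ and $a^2\Gamma(k)=b^2\Gamma''(k)$. None of $\Gamma(k),\Gamma'(k),\Gamma''(k)$ vanishes; in case (S) this uses $\cosh(\pi\sqrt3/2)>\sqrt2$. Thus $a=b=0$.
\end{proof}

\subsection{The free propagator}

We write $(\Box+m^2)u=F$ as a system for $\bz=((m+\px)u,u_t)$:
\begin{equation}\label{eq:system}
 \pt\bz=\cA\bz+(0,F),\qquad \cA=\begin{pmatrix}0&\px+m\\ \px-m&0\end{pmatrix}.
\end{equation}
The group $e^{t\cA}$ is unitary on $L^2$. One recovers $u=\cJ z_1$, where $\cJ=(m+\px)^{-1}$ is convolution with $e^{-mx}1_{x>0}$. The orthogonal projections onto right-moving and left-moving waves are
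\[
 \Pi_\pm=\tfrac12\bigl(1\pm i\sgn(D)(m^2+D^2)^{-1/2}\cA\bigr).
\]
On their ranges $e^{t\cA}=\exp(\mp it\sgn(D)\sqrt{m^2+D^2})$.

\begin{lemma}\label{lem:free}
{\rm(a)} $\|\cJ e^{t\cA}\bff\|_{L^4_tL^\infty_x}\les\|\bff\|_{L^2}$.

{\rm(b)} For $\nu>0$ there is $c_\nu>0$ such that, for every $l$, the convolution kernel of $e^{t\cA}\Pi_\pm P_{>\nu}$ is $O_{l,\nu}((|t|+|x|)^{-l})$ outside the set
\[
 c_\nu|t|-1\le\pm\sgn(t)\,x\le2|t|+1.
\]
\end{lemma}

\begin{proof}
At frequencies $\jap\xi\simeq2^j$ the standard dispersive estimate has the bound $2^{3j/2}|t|^{-1/2}$. By $TT^*$ and the Hardy-Littlewood-Sobolev inequality, the $L^2\to L^4_tL^\infty_x$ norm is $O(2^{3j/4})$. Since $\cJ$ gains $2^{-j}$, (a) follows.

For (b), choose $c_\nu$ such that $|\xi|(m^2+\xi^2)^{-1/2}\ge2c_\nu$ for $|\xi|\ge\nu$. Outside the stated set, the derivative of the phase has modulus $\gtrsim|t|+|x|\ge1$. Each integration by parts gains a factor $(|t|+|x|)^{-1}\jap\xi^{-1}$.
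\end{proof}

\section{Non-radiating Limit Solutions}\label{sec:limit}

In this section $\phi$ is $\delta$-close on $[0,\infty)$ or on $\R$, and all constants are absolute.

\subsection{Modulation and the energy-momentum potential}

By the implicit function theorem there are unique parameters $y(t)$, $c(t)$ for which
\[
 \brho(t)=\bphi(t,\cdot+y(t))-\bK_{c(t)}
\]
and $c(t)$ are small and both components of $\brho(t)$ are orthogonal to $K'$. Differentiating the two conditions gives a linear system for $(\dot y-c,\dot c)$ whose matrix is close to an invertible diagonal one. Thus
\begin{equation}\label{eq:mod}
 \|\brho\|_{\cH}+|c|+|\dot y|+|\ddot y|\les\delta,\qquad |\dot c|+|\dot y-c|\les\|e^{-|x|/2}\brho\|_{L^2}.
\end{equation}
For the bound on $\ddot y$, note that by parity the first condition reads $\int\phi K'(\cdot-y)\,dx=0$. Hence $\dot y=\int\phi_tK'(\cdot-y)\big/\int\phi K''(\cdot-y)$, which can be differentiated using \eqref{eq:main}. The quantities $y,\dot y,c$ pass to weak limits.

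Set
\[
 \fe=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad \fp=\phi_t\phi_x,\qquad \ell=\tfrac12\phi_t^2-\tfrac12\phi_x^2-W(\phi).
\]
Then $\pt\fe=\px\fp$ and $\pt\fp=\px(\phi_x^2+\ell)$. So there is a Lipschitz function $\Phi\in C^1$ with $\Phi_x=\int_{-\infty}^x\fe$ and $\Phi_t=\int_{-\infty}^x\fp$. For $v\in\R$,
\begin{equation}\label{eq:hess}
 (\pt+v\px)^2\Phi=(\phi_x+v\phi_t)^2+(1-v^2)\ell,\qquad \Box\Phi=-2W(\phi).
\end{equation}
The energy $E=\int\fe\,dx$ satisfies $E\simeq1$. We have $\int|\fe|\,dx\les1$ and
\begin{equation}\label{eq:step}
 |\Phi_x(t,x)-E\,1_{x>y(t)}|\les\delta^2+e^{-|x-y(t)|}.
\end{equation}
Where $\pm(x-y(t))\ge10$ we have $|\fp|\le\fe\simeq\phi_t^2+\phi_x^2+(\phi-\phi_\pm)^2$. The local energy inequality is therefore available there.

\subsection{Almost convexity}

Fix a smooth even function $\chi$ supported in the unit disc of $\R^2$, with $\iint\chi^2=1$. Let $\chi_R=R^{-2}\chi^2(\cdot/R)$. For $R\ge\delta^{-1/2}$ and $|v|\le\frac12$ define the space-time averages
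\[
 \Phi_R=\chi_R*\Phi,\qquad \Xi_R=\chi_R*(\phi_x+v\phi_t)^2.
\]
Then $|\Phi_R-\Phi|\les R$. If $\phi$ is only given for $t\ge0$, the next two lemmas refer to times $t\ge12R$.

\begin{lemma}\label{lem:pressure}
If $|x_0-y(t_0)|\ge20R$ and $\int_{|x-x_0|\le12R}\fe(t_0,x)\,dx\le100/R$, then
\[
 (\pt+v\px)^2\Phi_R(t_0,x_0)\ge\tfrac12\Xi_R(t_0,x_0)-CR^{-4}.
\]
\end{lemma}

\begin{proof}
Move $(t_0,x_0)$ to the origin and apply the Lorentz transformation with velocity $v$. It preserves $\ell$ and turns $\px+v\pt$ into $\sqrt{1-v^2}\,\px$. The square $[-3R,3R]^2$ in the new coordinates lies in the domain of determinacy of the given interval. There $u=\phi-\phi_\pm$ solves \eqref{eq:vac} and has energy $O(1/R)$ on each time slice. By \eqref{eq:hess} it suffices to prove
\begin{equation}\label{eq:ellbound}
 \Bigl|\iint\zeta^2\ell\Bigr|\le\tfrac12\|\zeta u_x\|^2+CR^{-2}.
\end{equation}
Here $\|\cdot\|$ is the space-time $L^2$ norm and $\zeta$ is the transform of $\chi(\cdot/R)$. It is supported in the disc of radius $2R$, and $|\partial^j\zeta|\les R^{-j}$.

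Put $X=\|\zeta u_x\|+R^{-1}$. Suppose that a function $h$ has $L^2_x$ norm $O(R^{-1/2})$ on each slice of that disc, and that $\|\zeta h_x\|\les X$. Then
\begin{equation}\label{eq:GN}
 \|\zeta h^2\|^2\les R^{-1}\int\|\zeta h\|_{L^\infty_x}^2dt\les R^{-1}\|\zeta h\|\,\|(\zeta h)_x\|\les X/R\le X^2.
\end{equation}
This applies to $u$. Now let $h=k*_xu$, where $k\in C_c^\infty(-1,1)$ has integral one. Then
\[
 h_{tt}+m^2h=F:=k'*_xu_x+k*_x\cN(u).
\]
Commuting $\zeta$ with such convolutions costs $O(R^{-1})$. Hence
\[
 \|\zeta(u-h)\|+\|\zeta h_x\|+\|\zeta F\|+\|\zeta F_x\|\les X.
\]
Multiplying the $x$-derivative of the equation for $h$ by $\zeta^2h_x$ and integrating gives $\|\zeta h_{tx}\|\les X$. So \eqref{eq:GN} also applies to $h$ and $h_t$. From the identity
\[
 m^2h^3=\bigl(h^2+2m^{-2}h_t^2\bigr)F-\pt\bigl(h^2h_t+\tfrac23m^{-2}h_t^3\bigr)
\]
and from $|u^3-h^3|\les(u^2+h^2)|u-h|$ we obtain $|\iint\zeta^2u^3|\les X^{3/2}R^{-1/2}$.

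By \eqref{eq:vac}, $\ell-\frac14\Box u^2$ is a linear combination of $u^3$ and $u^4$. The left-hand side of \eqref{eq:ellbound} is therefore $O(R^{-2}+X^{3/2}R^{-1/2}+X/R)$. Young's inequality finishes the proof.
\end{proof}

Let $q\in C^1(\R)$ satisfy $q(0)=0$, $q'(0)=\delta^{1/4}$ and $q'(1000R)=E-\delta^{1/4}$, with $q''$ constant on $(0,1000R)$ and $q''=R^{-2}$ elsewhere. Then $R^{-2}\le q''\le E/(1000R)$. For $a\in\R$ define
\begin{equation}\label{eq:wall}
 g_a(t)=\max_{x\in\R}\bigl[\Phi_R(t,x)-q(x-a-vt)\bigr].
\end{equation}

\begin{lemma}\label{lem:wall}
We have $|g_a(t)-\Phi(t,a+vt)|\les\delta^{1/2}R^2$. The distribution $g_a''$ is a measure with nonnegative singular part. For almost every $t$ and every maximizer $x_*$ in \eqref{eq:wall}, its density satisfies
\begin{equation}\label{eq:wallconvex}
 g_a''(t)\ge\tfrac12\Xi_R(t,x_*)-CR^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
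By \eqref{eq:step}, $\Phi(t,x+s)-\Phi(t,x)\le Es_++C\delta^2|s|+C$. Also
\[
 q(s)\ge Es_+-\delta^{1/4}|s|+\frac{s^2}{4R^2}-CR.
\]
So the maximum exists, and it differs from $\Phi(t,a+vt)$ by $O(\delta^{1/2}R^2+R)=O(\delta^{1/2}R^2)$.

Let $s_*=x_*-a-vt$. By maximality, for all $h>0$,
\begin{equation}\label{eq:second}
 \int(h-|s|)_+\,\px^2\Phi_R(t,x_*+s)\,ds\le\int(h-|s|)_+\,q''(s_*+s)\,ds,
\end{equation}
since the two sides are symmetric second differences. Take $h=200R$. The right-hand side is at most $40ER$. If $|x_*-y(t)|\le100R$, then \eqref{eq:step} shows that the left-hand side is at least $90ER$. Hence $|x_*-y(t)|>100R$.

By \eqref{eq:step} again, $q'(s_*)=\px\Phi_R(t,x_*)$ is within $O(\delta^2)$ of $0$ or of $E$. The distance from $s_*$ to $[0,1000R]$ is therefore at least $\frac12\delta^{1/4}R^2\ge50R$. Now take $h=50R$ in \eqref{eq:second}. The right-hand side equals $2500$, and the integrand on the left is nonnegative. The local energy inequality yields
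\[
 \int_{|x-x_*|\le12R}\fe(t,x)\,dx\le\int_{|s|\le14R}\px^2\Phi_R(t,x_*+s)\,ds\le\frac{100}R.
\]
Thus Lemma~\ref{lem:pressure} applies at $(t,x_*)$.

Finally, $g_a$ is the supremum over $s$ of the functions $t\mapsto\Phi_R(t,a+vt+s)-q(s)$, whose second derivatives are uniformly bounded. So $g_a$ is semiconvex. At almost every $t$ it has a second order Taylor expansion, with second derivative equal to the density of $g_a''$. The function with $s=s_*$ touches it from below at $t$. This gives $g_a''(t)\ge(\pt+v\px)^2\Phi_R(t,x_*)$, and \eqref{eq:wallconvex} follows.
\end{proof}

Put
\[
 \vartheta(T)=\delta^{1/3}T^{2/3}+\delta^{-1/2}.
\]
We call a Lipschitz function of $t$ \emph{almost convex} if on every interval of length $T$ it exceeds its chord by at most $C\vartheta(T)$.

\begin{corollary}\label{cor:convex}
The following functions are almost convex:
\begin{align*}
 &t\mapsto\Phi(t,a+vt) &&\text{for }a\in\R,\ |v|\le\tfrac12,\\
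 &Z_\theta(t):=\Phi(t,y(t))-\theta y(t) &&\text{for }\theta\in\{E/3,\,2E/3\}.
\end{align*}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:wall}, the first function exceeds its chords by $O(\delta^{1/2}R^2+T^2R^{-4})$. On the half-line we first shift the interval by $12R$, at the cost $O(R)$. Now choose $R=\max(\delta^{-1/2},\delta^{-1/12}T^{1/3})$.

By \eqref{eq:step}, $Z_\theta(t)\le\Phi(t,x)-\theta x+C$ for all $x$. To treat $Z_\theta$ on $[t_1,t_2]$, apply the first assertion to the line through $(t_1,y(t_1))$ and $(t_2,y(t_2))$.
\end{proof}

\begin{lemma}\label{lem:slopes}
If $F$ is almost convex on $[0,\infty)$, then $\sigma_+=\lim_{t\to\infty}F(t)/t$ exists, and
\[
 \limsup_{t\to\infty}|F(t+T)-F(t)-\sigma_+T|\les\vartheta(T)\quad\text{for all }T>0.
\]
If $F$ is almost convex on $\R$ and $\sigma_-=\lim_{t\to-\infty}F(t)/t$, then $\sigma_-\le\sigma_+$ and
\[
 \sigma_-T-C\vartheta(T)\le F(t+T)-F(t)\le\sigma_+T+C\vartheta(T)\quad\text{for all }t\in\R,\ T>0.
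\]
\end{lemma}

\begin{proof}
Let $s(I)$ be the slope of the chord over $I$. Suppose that $I\subset I'$ have the same left endpoint and $|I'|\le2|I|$. Then $s(I)\le s(I')+C\vartheta(|I|)/|I|$. Since $\vartheta(2^jT)\le2^{2j/3}\vartheta(T)$, iteration removes the restriction on $|I'|$. In the same way $s(I)\ge s(I')-C\vartheta(|I|)/|I|$ whenever $I\subset I'$ have the same right endpoint.

The first inequality gives $\limsup_Ts([0,T])\le\liminf_Ts([0,T])$, so $\sigma_+$ exists. For the other claims take $I=[t,t+T]$ and let $|I'|\to\infty$. For the lower bound on the half-line use $I'=[0,t+T]$.
\end{proof}

\subsection{Limit solutions}

\begin{definition}
A solution that is $\delta$-close on $\R$ is \emph{non-radiating with velocity $v$} if, for some $\sigma\in\R$, one has $y(t)=vt+o(t)$ and $\Phi(t,vt)=\sigma t+o(t)$ both as $t\to\infty$ and as $t\to-\infty$.
\end{definition}

In that case $|v|\les\delta$. By Corollary~\ref{cor:convex} and Lemma~\ref{lem:slopes}, for all $t,x$ and $T>0$,
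\begin{equation}\label{eq:flat}
 |\Phi(t+T,x+vT)-\Phi(t,x)-\sigma T|+|y(t+T)-y(t)-vT|\les\vartheta(T).
\end{equation}

\begin{proposition}\label{prop:limit}
Let $\phi$ be $\delta$-close on $[0,\infty)$. Then $v=\lim_{t\to\infty}y(t)/t$ exists. Every sequence $t_n\to\infty$ has a subsequence along which
\[
 \bphi(t_n,\cdot+y(t_n))\to\bphi_\infty(0)\quad\text{strongly in }\cH_R\text{ for all }R,
\]
where $\phi_\infty$ is $\delta$-close on $\R$ and non-radiating with velocity $v$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:slopes} to the two functions $Z_\theta$ and take linear combinations. We find $v$ and $\sigma$ such that $y(t)/t\to v$ and
\begin{equation}\label{eq:late}
 \limsup_{t\to\infty}\Bigl(|y(t+T)-y(t)-vT|+|\Phi(t+T,y(t+T))-\Phi(t,y(t))-\sigma T|\Bigr)\les\vartheta(T).
\end{equation}

Let $\phi_n=\phi(t_n+\cdot,y(t_n)+\cdot)$, with potentials $\Phi_n$ vanishing at the origin. Along a subsequence $\phi_n\to\phi_\infty$ and $\Phi_n\to\Psi$ locally uniformly, and $\bphi_n(t)\rightharpoonup\bphi_\infty(t)$ in every $\cH_R$ for every $t$. The limit solves \eqref{eq:main} and is $\delta$-close on $\R$. It is continuous in the energy space by Duhamel's formula. By \eqref{eq:late}, $y_\infty(t)=vt+o(t)$ and $\Psi(t,vt)=\sigma t+o(t)$ as $t\to\pm\infty$.

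Let $\Phi_\infty$ be the potential of $\phi_\infty$. The second identity in \eqref{eq:hess} gives $\Box(\Psi-\Phi_\infty)=0$, so
\[
 \Psi=\Phi_\infty+F_+(x+t)+F_-(x-t)
\]
with $F_\pm$ Lipschitz. The first identity with $v=\pm1$ and weak lower semicontinuity show that $F_\pm$ are convex. Restrict to the line $x=vt$. For each of the three terms on the right, the slope at $+\infty$ is at least the slope at $-\infty$. For $\Phi_\infty$ this is Lemma~\ref{lem:slopes}. For $\Psi$ the two slopes agree, so they agree for each term.

Hence $\phi_\infty$ is non-radiating and $F_\pm$ are affine. In particular $\fe_n(0)\to\fe_\infty(0)$ in distributions. Together with the weak convergence, this gives strong convergence in $\cH_R$.
\end{proof}

We call a point $(t,x)$ \emph{dilute} at scale $R$ if
\begin{equation}\label{eq:dilute}
 \int_{x-h}^{x+h}|\fe(t,x')|\,dx'\le c_0hR^{-2}\quad\text{for all }h\ge R,
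\end{equation}
where $c_0$ is a small absolute constant. Because of the energy of the kink, such a point satisfies $|x-y(t)|\gtrsim R^2/c_0$. Let $\cD$ be the set of dilute points, and $\cD_j$ its $jR$-neighborhood in $\R^2$.

\begin{proposition}\label{prop:dilute}
Let $\phi$ be non-radiating with velocity $v$. Let $R\ge\delta^{-1/2}$ and $R^2\le L\le\delta^{1/4}R^3$. Then for every square $Q$ of side $L$,
\[
 \iint_{Q\cap\cD_1}(\phi_x+v\phi_t)^2\,dx\,dt\les\delta^{1/4}\frac LR.
\]
\end{proposition}

\begin{proof}
Let $T=\delta^{1/4}R^3$. By \eqref{eq:flat}, $|g_a(t+T)-g_a(t)-\sigma T|\les\vartheta(T)\les\delta^{1/2}R^2$ for all $t$. Since $g_a''\ge-CR^{-4}$, it follows that
\begin{equation}\label{eq:gprime}
 |g_a'-\sigma|\les\delta^{1/2}R^2T^{-1}+TR^{-4}\les\delta^{1/4}/R.
\end{equation}

If $(t,x)$ is dilute, then \eqref{eq:dilute} holds with $Cc_0$ in place of $c_0$ at all times within $3R$ of $t$. For $h\le\frac12|x-y(t)|$ this is the local energy inequality. For larger $h$ it follows from $\int|\fe|\les1$. So if $c_0$ is small, then at every $(t,x)\in\cD_2$,
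\[
 |\px\Phi_R(t,x+s)-\px\Phi_R(t,x)|\le\tfrac12R^{-2}|s|\quad\text{for all }s\in\R.
\]

Define $a(t,x)$ by $q'(x-a-vt)=\px\Phi_R(t,x)$. Since $q''\ge R^{-2}$, each $(t,x)\in\cD_2$ gives the maximum in \eqref{eq:wall} for $a=a(t,x)$. Moreover $a(t,x')-a(t,x)\ge\frac12(x'-x)$ for $x'>x$. Because $|x-a-vt|\les R^2$, the values of $a$ on $2Q$ lie in an interval $J$ of length $O(L)$. Let $I$ be the time interval of $2Q$. Changing variables from $x$ to $a$ and using \eqref{eq:wallconvex} and \eqref{eq:gprime}, we obtain
\[
 \iint_{2Q\cap\cD_2}\Xi_R\les\int_J\int_I\bigl(g_a''+CR^{-4}\bigr)\,dt\,da\les L\Bigl(\frac{\delta^{1/4}}R+\frac L{R^4}\Bigr)\les\delta^{1/4}\frac LR.
\]
The left-hand side dominates the integral in the statement.
\end{proof}

\section{Far-Field Bounds}\label{sec:far}

\begin{proposition}\label{prop:far}
Let $\kappa,\gamma\in(0,\frac1{10})$ and $N\in\mathbb N$. If $\delta$ is small enough, then every non-radiating $\delta$-close solution satisfies
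\[
 \|P_{>\kappa}\bphi(t)\|_{\cH((x,x+1))}\le\delta^N\quad\text{whenever }|x-y(t)|\ge\delta^{-\gamma}.
\]
\end{proposition}

The proof occupies this section. By reflection symmetry we may assume $x>y(t)$. The letter $C$ denotes absolute constants. The constants in $\les$ and $O(\cdot)$ may depend on $\kappa,\gamma,N$.

\subsection{Set-up of the induction}

Let $d=\delta^{-\gamma/2}$ and $\Omega_s=\{(t,x):x\ge y(t)+sd\}$. Let $\theta$ be a fixed smooth function of $x-y(t)-d$ that equals $0$ below $-1$ and $1$ above $0$. Then $u=\theta(\phi-\phi_+)$ satisfies
\[
 \|(u,u_t)\|_{\cH}\le C\delta,\qquad(\Box+m^2)u=F:=\cN(u)+S,
\]
where $S$ is supported in $|x-y(t)-d|\le1$ and $\|S(t)\|_{L^2}\les\delta$. Let $\bz$ be as in \eqref{eq:system}. With a large absolute constant $B$, set for $0\le j\le240N$
\[
 \mu_j=B^{j-240N}\kappa,\qquad\eps_j=\delta^{\frac23+\frac j{120}},\qquad L_j=\delta^{1/8}\eps_j^{-2}.
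\]

Let $\lambda=1/\mu_0$. Denote by $\sM$ the space-time convolution with $\lambda^{-2}\jap{(t,x)/\lambda}^{-4}$. We use the weights
\[
 w_0=\sM(u^2+S^2)\les\delta^2,\qquad w_1=\jap{(x-y(t)-d)/\lambda}^{-2},\qquad w=w_0+w_1.
\]
Both $w_1$ and the image under $\sM$ of any nonnegative function are \emph{slowly varying}. By this we mean that such a weight $w_*$ satisfies
\[
 w_*(X+X')\le C\jap{X'/\lambda}^4w_*(X),\qquad|\partial^jw_*|\le C\lambda^{-j}w_*\quad(j=1,2).
\]
For a region $U\subset\R^{1+1}$ define
\[
 \|\bff\|_{X(U)}^2=\|1_U\bff\|_{L^\infty_tL^2_x}^2+\|1_U\cJ\bff\|_{L^4_tL^\infty_x}^2+\sup_{h\in\R}\iint_Uw(t,x+h)|\bff|^2\,dx\,dt.
\]
This square is subadditive in $U$. We prove by induction that
\begin{equation}\label{eq:Hj}
 \|P_{>\mu_j}\bz\|^2_{X(Q\cap\Omega_{2+4j})}\le\eps_j\quad\text{for every square $Q$ of side }L_j.
\end{equation}
For $j=0$ the left-hand side is $O(\delta^2L_0)=O(\delta^{19/24})$, which suffices.

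Assume \eqref{eq:Hj} for some $j<240N$. We drop the index $j$ and put
\[
 s=2+4j,\qquad\nu=B\mu/2,\qquad P'=P_{>B\mu}=P_{>\nu}P'.
\]
From now on $Q$ is any square of side $L$. Note that $\eps L^{1/2}=\delta^{1/16}$. Split $u=A+r$ into the \emph{slow} part $A=P_{\le\mu}u$ and the \emph{fast} part $r=P_{>\mu}u$.

Call an operator \emph{local} if it is convolution in $x$ with a finite measure that has finite moments of all orders. Examples are $\cJ$, $P'$ and $P'\px^{-1}$. On functions bounded in $L^\infty_tL^2_x$, the part of the measure outside $|x|\le d/10$ has a negligible effect, since $L$ is a fixed power of $\delta^{-1}$. So each of the three bounds in \eqref{eq:Hj} passes through a local operator, up to a constant, if $s$ is increased by one. In particular, with $r_\bullet$ standing for any of $r,r_x,r_t$,
\begin{equation}\label{eq:fast}
 \|r_\bullet\|^2_{L^\infty_tL^2_x}+\|r\|^2_{L^4_tL^\infty_x}+\sup_h\iint w(t,x+h)\,r_\bullet^2\les\eps\quad\text{on }Q\cap\Omega_{s+1}.
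\end{equation}
For the slow part we have the pointwise bound
\begin{equation}\label{eq:slow}
 A^2+A_x^2+A_t^2\les w_0.
\end{equation}
To see this, apply $|h(t)|^2+|h'(t)|^2\les\int_{t-1}^{t+1}(|h|^2+|h''|^2)$ to $A$ and $A_x$, and use $A_{tt}=A_{xx}-m^2A+P_{\le\mu}F$.

\subsection{A bilinear estimate}

\begin{lemma}\label{lem:bilinear}
Let $\bff\in L^2$ have Fourier support in $|\xi|\ge\nu$, and let $|I|\le10L$. Then
\[
 \int_I\!\int w_1|e^{t\cA}\bff|^2\les\|\bff\|_{L^2}^2,\qquad\int_I\!\int w_0|e^{t\cA}\bff|^2\les\delta^{1/16}\|\bff\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
We may assume that $\bff$ is real with norm one. Let $\psi$ be the corresponding free Klein-Gordon wave, with densities $\fe_\psi,\fp_\psi,\ell_\psi$. Then $|e^{t\cA}\bff|^2\le C\fe_\psi$ and
\[
 \ell_\psi=\tfrac14\Box\psi^2,\qquad\fe_\psi=\psi_x^2+m^2\psi^2+\ell_\psi.
\]
Double integrals are over $I\times\R$. Let $w_*$ be bounded and slowly varying. Integration by parts and $\lambda^{-1}\le\mu$ give
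\begin{equation}\label{eq:ellpsi}
 \Bigl|\iint w_*\ell_\psi\Bigr|\le C\mu^2\iint w_*\psi^2+C\|w_*\|_\infty.
\end{equation}
The function $\psi$ is the convolution of $\psi_x$ with $k(\nu x)$, for a fixed bounded and rapidly decaying $k$. Thus $\int w_*\psi^2dx\le C\nu^{-2}\int w_*\psi_x^2dx$, and so
\begin{equation}\label{eq:coercive}
 B^2\mu^2\iint w_*\fe_\psi\le C\iint w_*\psi_x^2+C\|w_*\|_\infty.
\end{equation}

\emph{The weight $w_1$.} Let $b=\int_{-\infty}^xw_1=O(1)$. Then
\[
 \frac d{dt}\int b\,\fp_\psi\,dx=-\int w_1\bigl(\psi_x^2+\ell_\psi+\dot y\,\fp_\psi\bigr)\,dx.
\]
Hence $\iint w_1\psi_x^2\le C\mu^2\iint w_1\fe_\psi+O(1)$. For $B$ large, \eqref{eq:coercive} gives the first estimate.

\emph{The weight $w_0$.} Let $\fe_u,\fp_u,\ell_u$ be the nonlinear densities of $\phi_++u$. Put
\[
 b_0=-\theta\int_x^\infty\fp,\qquad b_1=-\theta\int_x^\infty\fe.
\]
Both are $O(\delta^2)$. The conservation laws for $\phi$ give
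\[
 \px b_1\equiv\fe_u,\qquad\pt b_1\equiv\px b_0\equiv\fp_u,\qquad\pt b_0\equiv u_x^2+\ell_u,
\]
modulo terms supported in $|x-y(t)-d|\le1$ with $L^1_x$ norm $O(\delta^2)$. The image under $\sM$ of such a term is $O(\delta^2w_1)$. Consider
\[
 \mathcal I(t)=\int\bigl(\fe_\psi\,\sM b_0-\fp_\psi\,\sM b_1\bigr)\,dx=O(\delta^2).
\]
Using $\fe_u=u_t^2-\ell_u$ and $\fe_\psi=\psi_t^2-\ell_\psi$, we compute
\[
 \mathcal I'=\int\Bigl(\mathcal Q+(\psi_t^2-\psi_x^2)\,\sM\ell_u+2\ell_\psi\,\sM W(\phi_++u)+O(\delta^2w_1\fe_\psi)\Bigr)\,dx,
\]
where
\[
 \mathcal Q=\psi_x^2\,\sM(u_t^2)-2\psi_t\psi_x\,\sM(u_tu_x)+\psi_t^2\,\sM(u_x^2)\ge0.
\]
Since $\ell_u=\frac14\Box u^2+O(|u|^3+|uS|)$, we have $|\sM\ell_u|\le C\mu^2w_0+O(\delta^2w_1)$. The weight $\sM W(\phi_++u)\le Cw_0$ is slowly varying, so \eqref{eq:ellpsi} applies to it. Together with the first estimate, this yields
\begin{equation}\label{eq:Qbound}
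 \iint\mathcal Q\le C\mu^2\iint w_0\fe_\psi+O(\delta^2).
\end{equation}

Because $\mu\lambda\ge1$, for every function $h$,
\[
 \sM|P_{\le\mu}h|^2\le C\,\sM h^2,\qquad\sM|\px P_{\le\mu}h|^2\le C\mu^2\,\sM h^2.
\]
Apply the first inequality to $h=\psi_xu_t-\psi_tu_x$, with $\psi_x,\psi_t$ frozen at the point of evaluation. Apply the second to $h=u$. The result is
\[
 \psi_x^2\,\sM(A_t^2)\le C\mathcal Q+C\mu^2w_0\psi_t^2.
\]
Next apply $\sM$ to the identity $m^2A^2=A_t^2-A_x^2-\frac12\Box A^2+AP_{\le\mu}F$. Since $\lambda\ge B$ is large and $\delta$ is small, we obtain $w_0\le C\sM(A_t^2+r^2)+O(\delta^2w_1)$. Combining these bounds with \eqref{eq:Qbound} and \eqref{eq:coercive}, we get for $B$ large
\[
 \iint w_0\fe_\psi\les\delta^2+\iint\fe_\psi\,\sM(r^2).
\]

It remains to bound $\iint r^2\fe_\psi$ uniformly over translates of $\psi$ and $I$. Outside $\Omega_{s+1}$ we have $r^2\les\delta^2d^2w_1$, because $|r|\les\delta$ and $r$ decays rapidly to the left of the support of $u$. This region contributes $O(\delta)$. For $\Omega_{s+1}$, divide $\R$ into intervals $J_k$ of length $L$. By \eqref{eq:fast} and finite speed of propagation, its contribution is
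\[
 \les L^{1/2}\eps\sum_k\sup_{t\in I}\int_{J_k}\fe_\psi\,dx\les\delta^{1/16}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:duhamel}
Let $t_0\in I$, $|I|\le10L$, $\mathcal T=\Pi_\pm P_{>\nu}$ and $\bG=\bG_1+w_0^{1/2}\bG_2$. Then
\[
 \Bigl\|e^{(t-t_0)\cA}\mathcal T\bff+\int_{t_0}^te^{(t-t')\cA}\mathcal T\bG(t')\,dt'\Bigr\|_{X(I\times\R)}
 \les\|\bff\|_{L^2}+\|\bG_1\|_{L^1_tL^2_x}+\delta^{1/32}\log L\,\|\bG_2\|_{L^2_{t,x}}.
\]
\end{corollary}

\begin{proof}
The homogeneous estimate follows from Lemma~\ref{lem:free}(a) and from Lemma~\ref{lem:bilinear} applied to translates. Minkowski's inequality handles $\bG_1$. By duality, for every interval $I'\subset I$,
\[
 \Bigl\|\int_{I'}e^{-t'\cA}\mathcal Tw_0^{1/2}\bG_2\,dt'\Bigr\|_{L^2}\les\delta^{1/32}\|\bG_2\|_{L^2(I'\times\R)}.
\]
We may assume that $t_0$ is an endpoint of $I$. Bisect $I$ repeatedly, down to unit length. In each generation, consider the pairs $(t,t')$ that lie in different halves of the same interval. By the last bound, the homogeneous estimate and subadditivity, they contribute $O(\delta^{1/32}\|\bG_2\|_{L^2})$. There are $O(\log L)$ generations. For pairs in the same unit interval, use the $L^1_tL^2_x$ estimate and $w_0\les\delta^2$.
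\end{proof}

\subsection{Smallness on average}

The next lemma is the only place in this section where we use that $\phi$ is non-radiating.

\begin{lemma}\label{lem:average}
We have $\iint_{Q\cap\Omega_{s+3}}|P'\bz|^2\les\delta^{1/9}\eps L$.
\end{lemma}

\begin{proof}
Let $R=\delta^{1/8}/\eps\ge\delta^{-13/24}$. Then $L=\delta^{-1/8}R^2$, and Proposition~\ref{prop:dilute} applies. Within distance $R$ of $\cD\cap\Omega_{s+1}$ we have $u=\phi-\phi_+$. Also $r_x=P_{>\mu}(u_x+vu_t)-vr_t$. Hence
\[
 \iint_{Q\cap\Omega_{s+1}\cap\cD}r_x^2\les\delta^{1/4}L/R+v^2\eps L+O(\delta^\infty)\les\delta^{1/8}\eps L.
\]

We claim that at every $(t,x)\in\Omega_{s+1}\setminus\cD$,
\begin{equation}\label{eq:nondilute}
 1\les R^2\sum_h\frac1h\int_{-h}^hw(t,x+h')\,dh',
\end{equation}
where $h$ runs over the powers of two in $[R,CR^2]$. Indeed, \eqref{eq:dilute} fails for some $h\ge R$, and $h\le CR^2$ because $\int|\fe|\le C$. At the cost of a factor two we may take $h$ to be a power of two.

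If $\{t\}\times(x-h,x+h)$ leaves $\Omega_{s+1}$, then $|x-y(t)-d|\le CR^2$, and \eqref{eq:nondilute} holds thanks to $w_1$. Otherwise $\fe\les w_0+r^2+r_x^2+r_t^2$ on that interval, by \eqref{eq:slow}. The fast terms contribute $O(\eps)=O(\delta^{1/8}/R)$ to its energy, which is much less than $c_0hR^{-2}$. So \eqref{eq:nondilute} holds thanks to $w_0$.

Multiply \eqref{eq:nondilute} by $r_x^2$ and use \eqref{eq:fast}. The integral of $r_x^2$ over $Q\cap\Omega_{s+1}\setminus\cD$ is $O(R^2\eps\log R)$. Altogether,
\[
 \iint_{Q\cap\Omega_{s+1}}r_x^2\les\delta^{1/9}\eps L.
\]

The function $\tilde r=P'u$ and its $x$-derivative arise from $r_x$ by local operators. So they obey the same bound on $Q\cap\Omega_{s+2}$. Finally,
\[
 (\Box+m^2)\tilde r=P'\bigl(\cN(u)-\cN(A)\bigr)+P'S,\qquad|\cN(u)-\cN(A)|\les\delta|r|.
\]
Multiply this by $\zeta^2\tilde r$ and integrate, where $\zeta$ is a cutoff with bounded gradient that equals $1$ on $Q\cap\Omega_{s+3}$ and is supported in $2Q\cap\Omega_{s+2}$. This gives the bound for $\tilde r_t$.
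\end{proof}

\subsection{Normal form and conclusion}

Let $\cB$ be the bilinear Fourier multiplier with symbol
\[
 m^{-2}\bigl(3m^2+4(\xi_1^2+\xi_1\xi_2+\xi_2^2)\bigr)^{-1}.
\]
Up to a linear change of variables, its kernel is a two-dimensional Bessel potential. The kernel and its first derivatives are thus $O(|x|^{-1}e^{-|x|/C})$ for $x=(x_1,x_2)\in\R^2$. Put $\cB_1(h_1,h_2)=4\px\cB(\px h_1,h_2)-2m^2\cB(h_1,h_2)$. Shatah's normal form is
\[
 n_0=m^2\cB(u,u)+2\cB(u_x,u_x)+2\cB(u_t,u_t),\qquad n_1=\cB_1(u,u_t).
\]
Comparing symbols, one checks that
\[
 \pt n_0=n_1+4\cB(F,u_t),\qquad\pt n_1=(\px^2-m^2)n_0+u^2+\cB_1(u,F).
\]
Therefore $\bn=((m+\px)n_0,n_1)$ satisfies
\begin{equation}\label{eq:nf}
 (\pt-\cA)(\bz-\alpha\bn)=\bG:=(0,\beta u^3+S)-\alpha\bigl(4(m+\px)\cB(F,u_t),\ \cB_1(u,F)\bigr).
\end{equation}

Place the outer derivatives on the kernel. Each bilinear expression above is then an integral of products of translates, against a finite measure with finite moments of all orders. By Cauchy-Schwarz in one kernel variable, its value at $(h_1,h_2)$ is pointwise
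\begin{equation}\label{eq:bilpoint}
 \les\|h_1\|_{L^2}\,\bigl(|x|^{-1/2}e^{-|x|/C}\bigr)*|h_2|,
\end{equation}
and symmetrically. In particular $\bn$ and $\bG$ are bounded in $L^\infty_tL^2_x$.

\begin{lemma}\label{lem:nonlinear}
On $Q\cap\Omega_{s+3}$ we have $\|P'\bn\|_X\les\delta^{1/32}\eps^{1/2}$ and $P'\bG=\bG_1+w_0^{1/2}\bG_2$, with
\[
 \|\bG_1\|_{L^1_tL^2_x}\les\delta^{1/16}\eps^{1/2},\qquad\|\bG_2\|_{L^2_{t,x}}\les\eps^{1/2}.
\]
\end{lemma}

\begin{proof}
Terms containing $S$ are negligible in this region, as are translations by more than $d/10$. Insert $u=A+r$. A product of at most four slow factors has frequency at most $8\mu$ and is annihilated by $P'$. So every remaining term has a fast factor. We use \eqref{eq:fast}, \eqref{eq:slow} and the slow variation of $w_0$.

For $P'\bn$, the first and third parts of the $X$ norm are $O(\delta\eps^{1/2})$ by \eqref{eq:bilpoint}. Since $\cJ$ maps $L^2$ to $L^\infty$, the second part is controlled by the $L^4_tL^2_x$ norm on $2Q\cap\Omega_{s+2}$. Terms with two fast factors contribute $O(L^{1/4}\eps)=O(\delta^{1/32}\eps^{1/2})$. Terms with one slow factor are $O(\eps^{1/2})$ in $L^2_{t,x}$ and $O(\delta\eps^{1/2})$ in $L^\infty_tL^2_x$. They contribute $O(\delta^{1/2}\eps^{1/2})$.

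Each term of $\bG$ has three or four factors, of which at most one is differentiated. In a quartic term we bound one undifferentiated factor in $L^\infty$, keeping a fast one. If the three remaining factors are fast, the product is $O(L^{1/2}\eps^{3/2})$ in $L^1_tL^2_x$, and we put it in $\bG_1$. Otherwise we bound one slow factor by $w_0^{1/2}$. The product of the other two has $L^2_{t,x}$ norm $O(\eps^{1/2})$ if one of them is slow, and $O(L^{1/4}\eps)$ if both are fast.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
Let $Q=I\times J$ and $\tilde\bz=P'(\bz-\alpha\bn)$. Let $Q^*$ be the concentric square of side $20L$, and $U=Q^*\cap\Omega_{s+3}$. By Lemmas~\ref{lem:average} and~\ref{lem:nonlinear} there are times $t_\pm\in I\pm L$ with
\[
 \|(1_U\tilde\bz)(t_\pm)\|_{L^2}^2\les\delta^{1/16}\eps.
\]
We solve \eqref{eq:nf} from the future for right-moving waves and from the past for left-moving waves:
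\begin{equation}\label{eq:twosided}
 \tilde\bz(t)=\sum_\pm\Bigl(e^{(t-t_\pm)\cA}\Pi_\pm P_{>\nu}\tilde\bz(t_\pm)+\int_{t_\pm}^te^{(t-t')\cA}\Pi_\pm P_{>\nu}P'\bG(t')\,dt'\Bigr),\qquad t\in I.
\end{equation}
By Lemma~\ref{lem:free}(b), all kernels here decay rapidly outside the set
\[
 -2|t-t'|-1\le x-x'\le1-c_\nu|t-t'|.
\]

Let $(t,x)$ lie within spatial distance $d/2$ of $Q\cap\Omega_{s+4}$, and let $(t',x')\notin U$ with $t_-\le t'\le t_+$. Then either $|x-x'|\ge9L$ or $x-x'\ge d/2-C\delta|t-t'|$. In both cases we are outside the above set, and $|t-t'|+|x-x'|\ge d/2$. So we may multiply the data and the source in \eqref{eq:twosided} by $1_U$, with an error that is negligible in $X(Q\cap\Omega_{s+4})$. Corollary~\ref{cor:duhamel} and Lemma~\ref{lem:nonlinear} now give
\[
 \|P'\bz\|^2_{X(Q\cap\Omega_{s+4})}\les\delta^{1/16}(\log L)^2\eps.
\]

A square of side $L_{j+1}=\delta^{-1/60}L$ is covered by $O(\delta^{-1/30})$ squares of side $L$. Since $\frac1{16}-\frac1{30}>\frac1{120}$, we obtain \eqref{eq:Hj} for $j+1$.

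At $j=240N$ we have $\mu_j=\kappa$ and $\eps_j=\delta^{2N+2/3}$. Since $\delta^{-\gamma}=d^2$ and the operators $\cJ$, $P_{>\kappa}$ are local, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The theorem will follow from Proposition~\ref{prop:limit} and the next rigidity statement.

\begin{proposition}\label{prop:rigid}
Let $N\ge2$ be an integer and $M=10N$. If $\delta$ is small enough, then every non-radiating $\delta$-close solution satisfies
\[
 \eta:=\sup_{t\in\R,\ R\ge1}R^{-M}\|\brho(t)\|_{\cH_R}\le\delta^N.
\]
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of such solutions with $\delta=\delta_n\to0$ and $\delta^N<\eta\les\delta$. We mostly suppress $n$. Constants may depend on $N$ but not on $n$.

After a translation, $y(0)=0$ and $\|\brho(0)\|_{\cH_{R_n}}\ge\frac12\eta R_n^M$ for some $R_n\ge1$. Then $R_n^M\les\delta^{1-N}$, so $R_n\le\delta^{-1/10}$. Put
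\[
 K^n(t,x)=K_{c(0)}(x-c(0)t),\qquad U=\eta^{-1}(\phi-K^n),\qquad\bU=(U,U_t).
\]
By \eqref{eq:mod}, $|c(t)-c(0)|+|y(t)-c(0)t|\les\eta\jap t^2$. Hence, for all $t$ and $R\ge1$,
\begin{equation}\label{eq:growth}
 \|\bU(t)\|_{\cH_R}\les(R+\delta|t|)^M+t^2,\qquad\|\bU(0)\|_{\cH_{R_n}}\ge\tfrac12R_n^M.
\end{equation}
Since $K^n$ solves \eqref{eq:main},
\begin{equation}\label{eq:U}
 \bigl(\Box+W''(K^n)\bigr)U=-\tfrac12\eta\,W'''(K^n)U^2+O(\eta^2|U|^3).
\end{equation}

\medskip
\noindent\underline{\emph{Step 1: The radii $R_n$ are bounded.}}
Let $R\ge1$ and $\tau\in\R$. If $h\in H^2(\R)$ solves $-h''+(m^2-\tau^2)h=G$, then
\begin{equation}\label{eq:ode}
 \|(h',\jap\tau h)\|_{L^2(-2R,2R)}\les R^2\|(h',\jap\tau h)\|_{L^2(-1,1)}+R^2\|e^{-|x|/(2R)}G\|_{L^2}.
\end{equation}
For $\tau^2-m^2\ge-R^{-2}$ this follows from variation of constants, starting at points of $(-1,1)$. For the other $\tau$ it follows from the Green function, which together with its derivative is $O(Re^{-|x|/R})$.

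Take $R=R_n$ and $T=R^6\le\delta^{-3/5}$. For $|t|\le2T$, both $\phi$ and $K^n$ are within $O(e^{-|x|}+\delta)$ of $\phi_\pm$ on $\pm x\ge0$. So
\[
 |(\Box+m^2)U|\les(e^{-|x|}+\delta)|U|.
\]
Apply \eqref{eq:ode} to the Fourier transform in time of $\chi_0(t/T)U$. By Plancherel's theorem, \eqref{eq:growth} and $T^2\le R^M$,
\[
 \|\bU\|_{L^2((-1,1);\cH_{2R})}\les R^2T^{1/2}\bigl(T^2+(\delta+T^{-1})R^M\bigr).
\]
By the local energy estimate, the left-hand side controls $\|\bU(0)\|_{\cH_R}$. Thus
\[
 R^M\les R^{17}+(\delta^{1/2}+R^{-1})R^M.
\]
Since $M\ge20$, the sequence $R_n$ is bounded.

\medskip
\noindent\underline{\emph{Step 2: The fast part of $U$ is localized.}}
Let $\Lambda\simeq\delta^{-1/(100M)}$ be a power of two, and fix any $\kappa\in(0,\frac1{10})$. Proposition~\ref{prop:far}, the bound $\eta>\delta^N$ and the rapid decay of $P_{>\kappa}K^n$ give
\begin{equation}\label{eq:farU}
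 \|P_{>\kappa}\bU(t)\|_{\cH((x,x+1))}=O(\delta^\infty)\quad\text{for }|t|\le2\Lambda^2,\ |x|\ge\Lambda/2.
\end{equation}
We claim that, for every $l$,
\begin{equation}\label{eq:midU}
 \|P_{>\kappa}\bU(t)\|_{\cH((x,x+1))}\les_{l,\kappa}\jap t^2\jap x^{-l}+\delta^{9/10}\quad\text{for }|t|\le\Lambda^2,\ x\in\R.
\end{equation}

It suffices to prove the corresponding $L^2$ bound for $P_{>\kappa}\bz$, where now $\bz=((m+\px)U,U_t)$, and we may assume $|x|\le\Lambda$. Let $x\ge0$; the other case is the mirror image. Represent $P_{>\kappa}\bz(t)$ as in \eqref{eq:twosided}, with $t_\pm=t\pm\Lambda^2$ and with the source
\[
 (\Box+m^2)U=(m^2-W''(K^n))U+O(\eta U^2).
\]
The data terms are negligible by Lemma~\ref{lem:free}(b) and \eqref{eq:farU}. So is the contribution of the source from $|x'|\ge5\Lambda^2$. On $|x'|\le5\Lambda^2$ the quadratic term has $L^1_tL^2_x$ norm $O(\delta\Lambda^{4M+2})=O(\delta^{9/10})$.

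The linear term has $L^2$ norm $O(e^{-|x'|}\jap{t'}^2)$ on $(x',x'+1)$. The propagator from $L^2(x',x'+1)$ to $L^2(x,x+1)$ has norm
\[
 \les\jap{x'}^{l+4}\bigl(\jap x+|t-t'|\bigr)^{-l-4}.
\]
This is trivial if $\jap x+|t-t'|\les\jap{x'}$, and follows from Lemma~\ref{lem:free}(b) otherwise. Summing in $x'$ and integrating in $t'$ proves \eqref{eq:midU}.

\medskip
\noindent\underline{\emph{Step 3: A nonzero linear limit.}}
By \eqref{eq:growth}, along a subsequence $U\to U_\infty$ locally uniformly, and $\bU(t)\rightharpoonup\bU_\infty(t)$ in every $\cH_R$ for every $t$. The limit satisfies
\[
 (\pt^2+\cL)U_\infty=0,\qquad|U_\infty|\les\jap x^M+t^2.
\]
Both components of $\bU_\infty(0)$ are orthogonal to $K'$. The bound \eqref{eq:midU} holds for $U_\infty$ at all times, without the term $\delta^{9/10}$.

Suppose that $U_\infty=0$. Then $\Box U\to0$ locally uniformly, so $(\pt\pm\px)U$ is transported along null lines up to $o(1)$. Let $R=\sup R_n$ and fix a large $t$. Then
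\[
 \|(\pt\pm\px)U(0)\|_{L^2(-R,R)}=\|(\pt\pm\px)U(t)\|_{L^2(\mp t-R,\,\mp t+R)}+o(1).
\]
Weak convergence and \eqref{eq:growth} imply that $P_{\le\kappa}\bU(t)\to0$ strongly on bounded intervals. By \eqref{eq:midU} with $l=3$, the right-hand side is therefore $O(1/t)+o(1)$. As $t$ is arbitrary, $\bU(0)\to0$ in $\cH_R$. This contradicts \eqref{eq:growth}. Hence $U_\infty\ne0$.

\medskip
\noindent\underline{\emph{Step 4: The square of the limit does not radiate.}}
A \emph{test wave} is a function
\[
 \psi(t,x)=\int b(\tau)e^{-i\tau t}f\bigl(x,\pm\sqrt{\tau^2-m^2}\bigr)\,d\tau,\qquad b\in C_c^\infty((m,\infty)).
\]
Constants may now depend on $\psi$. Its Lorentz boost $\psi^n$ with velocity $c(0)$ solves $(\Box+W''(K^n))\psi^n=0$. This boost is a sum of powers of the boosted $\tanh$ times free waves. If $\kappa$ is small in terms of $b$, these free waves have frequencies $|\xi|\ge10\kappa$. Uniformly in $n$, they and their derivatives are bounded and decay rapidly in a region $|t|\ge C|x|$.

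Let $\zeta\in C_c^\infty(\R\setminus\{0\})$ and $R\ge1$. Let $\Theta$ be the product of $\zeta(x/R)$ with one of $\psi^n$, $\px\psi^n$, $W'''(K^n)\psi^n$. Then
\begin{equation}\label{eq:osc}
 |P_{\le4\kappa}\Theta(t,x)|\les_l(R+|t|+|x|)^{-l}\quad\text{for all }l,
\end{equation}
and the same holds without the boost. Indeed, replacing $\tanh$ and $K^n$ by their limits on either half-line causes an error of this size. What remains on each side is a cutoff at scale $R$ times a free wave with frequencies $|\xi|\ge10\kappa$. Its Fourier transform on $|\xi|\le8\kappa$ is $O(R^{-l})$, with all derivatives. For $|t|\gg R$ we use the rapid decay instead.

Multiply \eqref{eq:U} by $\chi_0(x/\Lambda)\psi^n$ and integrate. The left-hand side becomes
\[
 -\iint U\,[\px^2,\chi_0(x/\Lambda)]\psi^n.
\]
This is $O(\delta^\infty)$, by \eqref{eq:osc} for $P_{\le\kappa}U$ and by \eqref{eq:farU} for $P_{>\kappa}U$. Dividing by $\eta>\delta^N$, we find
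\[
 \iint\chi_0(x/\Lambda)\,\psi^nW'''(K^n)U^2=O(\delta^\infty)+O(\delta\Lambda^{3M+2})=o(1).
\]

Now let $\zeta(x)=\chi_0(x)-\chi_0(2x)$, and let $R\in[2,\Lambda]$ be a power of two. Write $U^2=(P_{\le\kappa}U)^2+P_{>\kappa}U\,(U+P_{\le\kappa}U)$. Using \eqref{eq:osc} for the first term and \eqref{eq:midU} for the second, we get
\[
 \Bigl|\iint\zeta(x/R)\,\psi^nW'''(K^n)U^2\Bigr|\les R^{-1}+\delta^{9/10}R^{M+2}.
\]
Sum these bounds over the scales between a fixed $R$ and $\Lambda$, and let $n\to\infty$. For every test wave and every power of two $R\geq1$, we obtain
\begin{equation}\label{eq:norad}
 \Bigl|\iint\chi_0(x/R)\,\psi\,W'''(K)\,U_\infty^2\Bigr|\les R^{-1}.
\end{equation}

\medskip
\noindent\underline{\emph{Step 5: The time frequencies of the limit.}}
Let $\Sigma=\{0,\pm\sqrt3,\pm2\}$ in case (K) and $\Sigma=\{0,\pm1\}$ in case (S). We claim that the Fourier transform of $U_\infty$ in time is supported in $\Sigma$.

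Let $\Theta=\int e^{-i\tau t}G(\tau,x)\,d\tau$ with $G\in C_c^\infty((\R\setminus\Sigma)\times\R)$. Since $U_\infty$ is real, it suffices to treat $G$ supported in $|\tau|<m$ or in $\tau>m$. In the first case the resolvent of $\cL$ gives a Schwartz function $\Theta_1$ with $(\pt^2+\cL)\Theta_1=\Theta$. So $\iint U_\infty\Theta=0$.

In the second case solve $(\cL-\tau^2)G_1=G$ with $G_1=0$ for large negative $x$, and put $\Theta_1=\int e^{-i\tau t}G_1\,d\tau$. For large positive $x$, $\Theta_1$ is a sum of two test waves. For large $R$,
\[
 \iint U_\infty\Theta=\iint U_\infty\,[\px^2,\chi_0(x/R)]\Theta_1.
\]
The right-hand side tends to zero by \eqref{eq:osc} and the rapid spatial decay of $P_{>\kappa}U_\infty$. This proves the claim.

In view of the growth bound on $U_\infty$, it follows that
\[
 U_\infty(t,x)=\sum_{\omega\in\Sigma}\sum_{j=0}^2t^je^{i\omega t}V_{\omega,j}(x).
\]
Each $V_{\omega,j}$ is a finite linear combination of time slices of $U_\infty$, so it is polynomially bounded. For each $\omega$, the nonzero coefficient with the largest $j$, if there is one, solves $\cL V=\omega^2V$.

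\medskip
\noindent\underline{\emph{Step 6: Contradiction.}}
Suppose that some $\omega\in\Sigma$, $\omega>0$, has such a top coefficient $V=V_{\omega,j}\ne0$. The number $2\omega$ exceeds $m$, and $\omega+\omega$ is its only representation as a sum of two elements of $\Sigma$. Choose $b(\tau)$ equal to $(\tau-2\omega)^{2j}$ near $2\omega$, with support disjoint from the other points of $\Sigma+\Sigma$. Then $\int\psi\,U_\infty^2\,dt$ is a nonzero constant times
\[
 V(x)^2f\bigl(x,\pm\sqrt{4\omega^2-m^2}\bigr).
\]
By \eqref{eq:norad} for both signs and Lemma~\ref{lem:fgr}, $V=0$, a contradiction.

Since $U_\infty$ is real, only $\omega=0$ occurs. So $U_\infty$ is a polynomial in $t$ whose top coefficient is a multiple of $K'$. But $\int U_\infty K'\,dx$ is affine in $t$ and has zero Cauchy data at $t=0$. Hence that coefficient vanishes and $U_\infty=0$. This contradicts Step~3.
\end{proof}

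\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (K) we use orbital stability \cite{HPW}, in the form given in \cite[Theorem~1]{KMMV}: if $\|\bphi(0)-\bK_0\|_{\cH}\le\delta$ with $\delta$ small, then the solution is global and $C\delta$-close on $\R$. In both cases, then, $\phi$ is $C\delta$-close on $[0,\infty)$. Let $y$ be its modulation parameter, and let $v$ be given by Proposition~\ref{prop:limit}.

Choose $t_n\to\infty$ realizing the upper limit in \eqref{eq:thm}, and pass to a non-radiating limit $\phi_\infty$. Then $y_\infty(0)=0$, and the upper limit equals
\[
 \|\bphi_\infty(0)-\bK_v\|_{\cH_R}+|\dot y_\infty(0)-v|,\qquad R=\delta^{-1/20}.
\]
Apply Proposition~\ref{prop:rigid} with an integer $N'>4N$. Together with \eqref{eq:mod} it gives
\[
 \|\brho_\infty(0)\|_{\cH_R}\les\delta^{N'/2},\qquad|\dot c_\infty|+|\dot y_\infty-c_\infty|\les\delta^{N'}\quad\text{on }\R.
\]
By \eqref{eq:flat} with $T=\delta^{-3N'/4}$,
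\[
 |c_\infty(0)-v|\les\delta^{N'}T+\vartheta(T)/T\les\delta^{N'/4}.
\]
So the upper limit is $O_{N'}(\delta^{N'/4})$. This is at most $\delta^N$ if $\delta_N$ is small enough.
\end{proof}

\end{document}
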